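\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\ddV}{i\partial_V\bar\partial_V}

\begin{document}

\title{Canonical positivity of hyperbolic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a nonsingular holomorphic foliation of arbitrary rank $r$ on a
projective manifold $X$. We show that if no entire curve is tangent to $V$,
then the leaves carry complete K\"ahler--Einstein metrics, whose volume forms
vary continuously and plurisubharmonically on $X$. Hence $K_V$ is nef of
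numerical dimension at least $r$, with an effective lower bound for the degree
of $c_1(K_V)^r$. The numerical dimension equals $r$ exactly when the foliation
becomes a product on the universal cover of $X$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The conjectures of Kobayashi~\cite{Kob}, Green--Griffiths~\cite{GG} and Lang
relate the entire curves of a projective manifold to its canonical bundle, in
both directions. Positivity of $K_X$ should confine the entire curves, and
their absence should force positivity of $K_X$.

In the first direction, Diverio, Merker and Rousseau~\cite{DMR} treated generic
hypersurfaces of explicitly large degree, and Guo, Hou and Xie~\cite{GHX} have
recently announced the case of all surfaces. In the second direction, a recent
preprint of OpenAI~\cite{OAI} proves that a compact K\"ahler manifold without
entire curves has ample canonical bundle; see also
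Li--Sun--Wang--Zhou~\cite{LSWZ} and Qin--Tian~\cite{QT}.

The jet method of~\cite{DMR} takes place in Demailly's category of
\emph{directed manifolds} $(X,V)$, where $V\subset T_X$ is a subbundle and only
curves tangent to $V$ are considered~\cite{Dem97}. The canonical bundle is then
$K_V=\det V^*$, and Demailly~\cite{Dem11} showed that its bigness yields
differential equations for the entire curves. Here we ask the opposite question
for integrable $V$: what does hyperbolicity impose on $K_V$?

It cannot impose bigness. On an irreducible compact quotient of the bidisc, the
two tautological foliations are hyperbolic, and yet no power of their canonical
bundles has a nonzero section. These foliations occupy a special place in
McQuillan's classification~\cite{McQ}, and they are responsible for the failure
of jet differentials on such quotients~\cite{DR}. Our main result gives the
correct statement, in any rank and any dimension. Recall that the numerical
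dimension $\nu(F)$ of a nef line bundle $F$ is the largest $k$ with
$c_1(F)^k\neq0$.

\begin{theorem}\label{main}
Let $X$ be a connected complex projective manifold of dimension $n$, and let
$V\subset T_X$ be an integrable holomorphic subbundle of rank $r\geqslant1$.
Assume that no nonconstant entire curve is tangent to $V$. Then:
\begin{itemize}
\item[\bf(i)] every leaf carries a complete K\"ahler metric with
$\Ric\omega=-\omega$, and these metrics form a continuous Hermitian metric on
$V$;
\item[\bf(ii)] the induced metric on $K_V$ has positive curvature current on
$X$; the bundle $K_V$ is nef, and $\nu(K_V)\geqslant r$;
\item[\bf(iii)] $\nu(K_V)=r$ if and only if the universal cover of $X$ is
biholomorphic to a product $M\times T$ in which the leaves are the submanifolds
$M\times\{t\}$.
\end{itemize}
\end{theorem}

For $r=n$, this is the projective case of the theorem of~\cite{OAI}. For $r=1$,
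part {\bf(i)} is due to Candel~\cite{Can}, the positivity in {\bf(ii)} is due to
Brunella~\cite{Bru1,Bru2}, and on surfaces {\bf(iii)} belongs to the work of
Brunella and McQuillan~\cite{Bru1,McQ}. For smooth families of canonically
polarized manifolds, {\bf(ii)} and {\bf(iii)} follow from
Schumacher's theorem~\cite{Sch}. Campana and P\u aun~\cite{CP} proved in any
rank that $K_V$ is pseudoeffective unless the leaves are uniruled. To our
knowledge, the three assertions are new for foliations with noncompact leaves of
dimension $r\geqslant2$.

\begin{corollary}
A nonsingular foliation of codimension one without entire curves on a
projective manifold either has big and nef canonical bundle, or becomes a
product on the universal cover.
\end{corollary}

The inequality $\nu(K_V)\geqslant r$ has an effective form. Fix a K\"ahler form
$\omega_0$ on $X$, and let
\[
B:=\sup\big\{|f'(0)|_{\omega_0}\;:\;f\colon\Delta\to X
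\text{ holomorphic and tangent to }V\big\},
\]
where $\Delta$ is the unit disc. By Brody's lemma~\cite{Dem97}, $B$ is finite if
and only if no nonconstant entire curve is tangent to $V$.

\begin{theorem}\label{effective}
Under the assumptions of Theorem~\ref{main},
\[
\big(2\pi c_1(K_V)\big)^r\cdot[\omega_0]^{n-r}\;\geqslant\;
\frac{1}{e\,\binom nr\,(2B)^{2r}}\;[\omega_0]^n .
\]
\end{theorem}

The proof has two main steps. Since the leaves need not be compact, and $K_V$
may have no sections, both have to rely on pointwise estimates.

The first step is a Schwarz lemma in which hyperbolicity replaces the negative
curvature assumed by Yau~\cite{Yau}. The idea of reading curvature from the
second variation of a functional on holomorphic discs comes
from~\cite{OAI}; see also~\cite{LSWZ}. We let the center of the disc move. The
resulting inequalities are sharp for small discs, and they bound the metric
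itself from below, in addition to its volume form. The continuity method of Wu
and Yau~\cite{WY16,WY20} then gives {\bf(i)}.

The second step is the transverse positivity. Over an affine open subset of $X$,
the domain of existence of a local first integral is a Stein manifold which
contains the holonomy covers of the leaves as components of fibers. It plays the
role of the covering tubes of Ilyashenko~\cite{Ily} and Brunella in rank one. On
it we use the plurisubharmonic variation of Bergman kernels~\cite{Ber,GZ}, and
we reach the K\"ahler--Einstein metric by Tsuji's iteration~\cite{Tsu}. Part
{\bf(iii)} follows from a weak form of Schumacher's identity.

We do not prove the Green--Griffiths--Lang conjecture, which goes in the
opposite direction and remains open in dimension at least three. Nor do we treat
singular foliations: the bounded geometry of the leaves is used throughout.

\section{Preliminaries}

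In Sections~2 to~4, $(X,\omega_0)$ may be any compact K\"ahler manifold. The
subbundle $V$ is integrable of rank $r$, and $B<\infty$.

\subsection{Notation}
For $\omega=i\sum g_{j\bar k}\,dz_j\wedge d\bar z_k$ we put
$|v|^2_\omega=\sum g_{j\bar k}v_j\bar v_k$, $\det\omega=\det(g_{j\bar k})$ and
$\Ric\omega=-\ddb\log\det\omega$. Other $(1,1)$-forms are evaluated on vectors
in the same way. We abbreviate $|\cdot|_{\omega_0}$ to $|\cdot|_0$. Since the
curvature of $\omega_0$ is bounded, there is $C_0\geqslant0$ such that
\begin{equation}\label{C0}
\partial_t\partial_{\bar t}\log|v(t)|_0^2\geqslant-C_0\,|x'(t)|_0^2
\end{equation}
for every holomorphic family of nonzero vectors $v(t)\in T_{X,x(t)}$.

Let $\mathcal D$ be the set of holomorphic maps $\Delta\to X$ tangent to $V$,
and let $\mathcal D_x$ be the subset defined by $f(0)=x$. Each $f\in\mathcal D$
is a holomorphic map into one leaf, and satisfies
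\begin{equation}\label{brody}
|f'(z)|_0\leqslant B/(1-|z|^2).
\end{equation}
So $\mathcal D$ and $\mathcal D_x$ are compact for locally uniform convergence.

We write $d\lambda$ for the area measure of mass one on $\Delta$, and
$M_\rho(u)$ for the mean of $u$ on the circle $|z|=\rho$. Thus
\begin{equation}\label{jensen}
\tfrac{\rho}{2}\,\partial_\rho M_\rho(u)=\int_{|z|<\rho}u_{z\bar z}\,d\lambda,
\qquad
M_\rho(\bar zu)=\int_{|z|<\rho}u_z\,d\lambda .
\end{equation}

\subsection{The leafwise Monge--Amp\`ere equation}
A function or a tensor is \emph{leafwise smooth} if it is smooth on every leaf,
and if, in flow boxes, it is continuous together with all its derivatives along
the leaves. A \emph{leafwise K\"ahler metric} is a leafwise smooth Hermitian
metric on $V$ which is K\"ahler on each leaf. For such a metric, the leaves and
their coverings are complete, and the plaques of a finite atlas give them
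uniformly bounded geometry in the sense of Cheng and Yau. We write $\ddV$ for
the operator along the leaves. Ricci forms are also taken along the leaves.

\begin{proposition}\label{MA}
Let $\varpi$ be a leafwise K\"ahler metric and let $h$ be a leafwise smooth real
function. There is a leafwise smooth function $u$ such that $\varpi+\ddV u$ is a
leafwise K\"ahler metric and $(\varpi+\ddV u)^r=e^{u+h}\varpi^r$.
\end{proposition}

\begin{proof}
We use the following theorem of Cheng and Yau~\cite{CY}; see
also~\cite{WY20}. On a complete K\"ahler manifold of bounded geometry, if $h$ is
bounded with all its derivatives, then this equation has a unique solution $u$
which is bounded with all its derivatives and for which $\varpi+\ddb u$ is
uniformly equivalent to $\varpi$. The bounds depend only on those of the data.

Solving on each leaf, we get a function $u$ on $X$ with uniform bounds. To check
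continuity, let $x_j\to x$, and let $\pi\colon\widehat L\to X$ be the universal
cover of the leaf of $x$. By the local stability theorem of Reeb, on every
relatively compact domain of $\widehat L$ containing the base point, $\pi$ is a
$C^\infty$ limit of local diffeomorphisms $\pi_j$ into the leaves of the $x_j$,
which send points tending to the base point to the $x_j$. Any subsequence of
$u\circ\pi_j$ has a further subsequence converging in $C^\infty_{\rm loc}$ to a
solution on $\widehat L$ with the same bounds. By uniqueness the limit is
$u\circ\pi$. So $u$ and its leafwise derivatives are continuous at $x$.
\end{proof}

\section{Extremal discs}

In this section $\omega$ is a leafwise K\"ahler metric with
\begin{equation}\label{ric}
\Ric\omega\geqslant-\omega ,
\end{equation}
and $|\cdot|$, $\langle\cdot,\cdot\rangle$ refer to $\omega$. Fix
$\varepsilon\in\{0,1\}$ and an increasing convex function $\chi$ on $[0,\infty)$
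with $\chi(0)=0$. Put
\[
G(z)=2-|z|^2-\varepsilon\log|z|^2 .
\]
This weight decreases with $|z|$ and equals $1$ on $\partial\Delta$. For
$f\in\mathcal D$, set
\[
\mathcal E(f)=\int_\Delta G\,|f'|^2\,d\lambda,\qquad
s(f)=|f'(0)|_0^2,\qquad
\Phi(f)=\mathcal E(f)-\chi\big(s(f)\big).
\]
By Fatou's lemma, $\Phi$ is lower semicontinuous. It therefore attains its
minimum on $\mathcal D$ and on each $\mathcal D_x$. Constant discs show that
these minima are $\leqslant0$.

Let $f$ be a minimizer on $\mathcal D$ or on some $\mathcal D_x$. We write
$s=s(f)$ and $a=\int_\Delta|f'|^2d\lambda\leqslant\mathcal E(f)$. We assume that
$\chi$ is smooth near $s$.

\subsection{Regularity and deformations}

\begin{lemma}\label{lip}
The derivative $f'$ is bounded on $\Delta$.
\end{lemma}

\begin{proof}
Let $\zeta\in\partial\Delta$ and $0<\delta<1/4$. Let $\phi$ be a conformal map
of $\Delta$ onto $\Omega=\Delta\setminus\overline{D}(\zeta,\delta)$ fixing $0$.
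The number $-\log|\phi'(0)|$ is the integral of $-\log|z|$ against the harmonic
measure of $\Omega$ at $0$. The integrand vanishes on $\partial\Delta$, and it is
$O(\delta)$ on the remaining arc, whose harmonic measure is $O(\delta)$. Hence
$1-|\phi'(0)|^2=O(\delta^2)$.

Since $|\phi(z)|\leqslant|z|$, we have $G\leqslant G\circ\phi$, and so
$\mathcal E(f\circ\phi)\leqslant\int_\Omega G|f'|^2d\lambda$. The inequality
$\Phi(f)\leqslant\Phi(f\circ\phi)$ now gives
\[
\int_{\Delta\cap D(\zeta,\delta)}|f'|^2\,d\lambda
\leqslant\chi(s)-\chi\big(|\phi'(0)|^2s\big)=O(\delta^2),
\]
uniformly in $\zeta$. By~\eqref{brody}, there is $c>0$ such that $f$ maps each
disc $D\big(z,c(1-|z|)\big)$ into one of finitely many relatively compact
coordinate charts of $X$. The mean value inequality for the components of $f'$
on this disc concludes the proof.
\end{proof}

Thus $f$ extends to a Lipschitz map from $\overline\Delta$ to its leaf $L$.

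\begin{lemma}\label{frame}
There is a holomorphic frame $e_1,\dots,e_r$ of $f^*V$, continuous on
$\overline\Delta$ and orthonormal on $\partial\Delta$, with the following
property. For all polynomials $p_1,\dots,p_r$, the section $\xi=\sum p_je_j$ is
the velocity at $t=0$ of a holomorphic family $f_t\in\mathcal D$ with $f_0=f$,
for which $\mathcal E(f_t)$ is smooth in $t$, and at $t=0$
\begin{equation}\label{variations}
\partial_t\,\mathcal E(f_t)=\int_\Delta G\,\partial_z\langle\xi,f'\rangle\,d\lambda,
\qquad
\partial_t\partial_{\bar t}\,\mathcal E(f_t)
=Q(\xi):=\int_\Delta G\,\big(|\xi|^2\big)_{z\bar z}\,d\lambda .
\end{equation}
If $\xi=z\,e$, then $f_t(0)=f(0)$ and $f_t'(0)=f'(0)+t\,e(0)$.
\end{lemma}

\begin{proof}
By a theorem of Forstneri\v c~\cite[Theorem~1.2]{For}, the graph of a continuous
map $\overline\Delta\to L$ which is holomorphic on $\Delta$ has a neighborhood in
$\C\times L$ that is biholomorphic, over $\C$, to an open subset of
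$\C\times\C^r$. In these coordinates $f$ is a Lipschitz map
$\overline\Delta\to\C^r$, and $\omega$ is given along $f|_{\partial\Delta}$ by a
Lipschitz positive definite matrix function.

We apply the Wiener--Masani factorization in H\"older classes~\cite{WM,CG}. It
provides a holomorphic map $E\colon\Delta\to{\rm GL}_r(\C)$, invertible and of
class $C^{3/4}$ on $\overline\Delta$, whose columns $e_j$ are orthonormal for this
matrix function on $\partial\Delta$. Cauchy's estimates give
$|E'|=O\big((1-|z|)^{-1/4}\big)$.

Put $f_t=f+t\xi$ in the same coordinates. For small $t$, the function $|f_t'|^2$
and each of its derivatives in $t$ are $O\big((1-|z|)^{-1/2}\big)$, so we may
differentiate under the integral sign. If $\kappa(z,t)$ is the pull-back of a
local K\"ahler potential, then $|f_t'|^2=\kappa_{z\bar z}$, while
$\langle\xi,f'\rangle=\kappa_{t\bar z}$ and $|\xi|^2=\kappa_{t\bar t}$ at $t=0$.
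This gives~\eqref{variations}. The last assertion is clear from the formula for
$f_t$.
\end{proof}

\subsection{The trace of the second variation}
Let $P(z)$ be the Gram matrix of the frame, so that $P=I$ on $\partial\Delta$.
By~\eqref{ric},
\begin{equation}\label{logdet}
(\log\det P)_{z\bar z}=-\Ric\omega(f')\leqslant|f'|^2 .
\end{equation}
The function
\[
\Psi=\tr P-r-\log\det P
\]
is nonnegative, and it vanishes on $\partial\Delta$.

\begin{lemma}\label{trace}
One has
\begin{equation}\label{mode1}
\chi'(s)\sum_j|e_j(0)|_0^2\leqslant(2+\varepsilon)\,r+a .
\end{equation}
If moreover $\varepsilon=0$, $s>0$ and $f$ minimizes $\Phi$ on all of
$\mathcal D$, then
\begin{equation}\label{mode0}
\int_\Delta\Psi\,d\lambda\leqslant2a+C_0\,s\,(2r+a).
\end{equation}
\end{lemma}

\begin{proof}
For a smooth function $u$ on $\Delta$, Green's formula reads
\begin{multline}\label{green}
\int_{|z|<\rho}G\,u_{z\bar z}\,d\lambda
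=G(\rho)\,\tfrac\rho2\,\partial_\rho M_\rho(u)
+(\rho^2+\varepsilon)M_\rho(u)\\
-\varepsilon\,u(0)-\int_{|z|<\rho}u\,d\lambda .
\end{multline}
As $M_\rho(\Psi)$ is nonnegative and tends to $0$, there are radii $\rho\to1$
with $\partial_\rho M_\rho(\Psi)\leqslant0$. At these radii, \eqref{jensen}
and~\eqref{logdet} give
\[
\tfrac\rho2\,\partial_\rho M_\rho(\tr P)
\leqslant\tfrac\rho2\,\partial_\rho M_\rho(\log\det P)\leqslant a .
\]

Take $u=|z|^2\tr P$ in~\eqref{green} and pass to the limit along these radii. We
obtain $\sum_jQ(ze_j)\leqslant(2+\varepsilon)r+a$. The deformation with velocity
$ze_j$ fixes the center. Minimality and the convexity of $\chi$ therefore give
$Q(ze_j)\geqslant\chi'(s)|e_j(0)|_0^2$. This proves~\eqref{mode1}.

For the second assertion, take $u=\tr P$. We obtain
\[
\sum_jQ(e_j)\leqslant a+r-\int_\Delta\tr P\,d\lambda .
\]
The deformation with velocity $e_j$ is now admissible. Since $\chi\circ\exp$ is
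increasing and convex, minimality and~\eqref{C0} give
$Q(e_j)\geqslant-C_0\,s\chi'(s)|e_j(0)|_0^2$. With~\eqref{mode1}, this yields
\[
\int_\Delta(\tr P-r)\,d\lambda\leqslant a+C_0\,s\,(2r+a).
\]
Finally, \eqref{jensen} and~\eqref{logdet} give
$M_\rho(\log\det P)\geqslant2a\log\rho$, whence
$\int_\Delta\log\det P\,d\lambda\geqslant-a$. Inequality~\eqref{mode0} follows.
\end{proof}

\section{K\"ahler--Einstein metrics on the leaves}

\subsection{A Schwarz lemma}

\begin{theorem}\label{schwarz}
There is a constant $c>0$, depending only on $r$, $B$ and $C_0$, such that every
leafwise K\"ahler metric with $\Ric\omega\geqslant-\omega$ satisfies
$\omega\geqslant c\,\omega_0$ on $V$.
\end{theorem}

\begin{proof}
Put
\[
C_1=2+C_0(2r+B^2),\qquad C_2=2C_1B+\sqrt{2C_1},\qquad\Lambda=4C_2\,e^{2C_2B}.
\]
We apply Section~3 with $\varepsilon=0$ and $\chi(s)=s\,e^{\Lambda(\sqrt s-B)}$.
It suffices to prove that $\Phi\geqslant0$ on $\mathcal D$. Indeed, applying this
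to the discs $z\mapsto f(\delta z)$ and letting $\delta\to0$, we get
$\frac32|f'(0)|^2\geqslant e^{-\Lambda B}|f'(0)|_0^2$ for every
$f\in\mathcal D$.

Suppose then that a minimizer $f$ on $\mathcal D$ has $\Phi(f)<0$. We have $s>0$
and
\begin{equation}\label{small}
a\leqslant\mathcal E(f)<\chi(s)\leqslant s\leqslant B^2 .
\end{equation}

\smallskip\noindent{\em The frame is nearly orthonormal.}
By~\eqref{mode0} and~\eqref{small}, $\int\Psi\,d\lambda\leqslant C_1s$. Each
eigenvalue $p$ of $P$ satisfies $p-1-\log p\leqslant\Psi$. For $x\geqslant0$, both
$x-\log(1+x)$ and $e^{-x}-1+x$ are at least $x^2/(2+2x)$. Hence, with
$\Theta=2\Psi+\sqrt{2\Psi}$,
\begin{equation}\label{near}
e^{-\Theta}I\leqslant P\leqslant(1+\Theta)I,
\qquad
\eta:=\int_\Delta\Theta\,d\lambda\leqslant C_2\sqrt s .
\end{equation}

Write $f'=\sum u_je_j$. The map $u\colon\Delta\to\C^r$ is bounded and
holomorphic. Let $w=u(0)$ and $e=\sum w_je_j$, so that $e(0)=f'(0)$. We denote by
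$\|\cdot\|$ the standard norm of $\C^r$. The function $\log\|u\|$ is subharmonic,
the radial measure $\frac23G\,d\lambda$ has mass one, and $G\leqslant2$. So
Jensen's inequality and~\eqref{near} give
\begin{equation}\label{lower}
\mathcal E(f)\geqslant
\tfrac32\exp\Big(\tfrac23\int_\Delta G\log|f'|^2\,d\lambda\Big)
\geqslant\tfrac32\,\|w\|^2e^{-4\eta/3}.
\end{equation}

\smallskip\noindent{\em Two first variations.}
Put
\[
J=\int_\Delta|z|^2|f'|^2\,d\lambda,\qquad
J'=\int_\Delta|z|^2|e|^2\,d\lambda\leqslant\big(\tfrac12+\eta\big)\|w\|^2 .
\]
Along the deformation with velocity $ze$, we have $s(f_t)=|1+t|^2s$. We integrate
by parts in~\eqref{variations}, using~\eqref{jensen} and $G_z=-\bar z$. The
vanishing of $\partial_t\Phi(f_t)$ at $t=0$ becomes
\[
s\chi'(s)=\lim_{\rho\to1}M_\rho\big(\langle e,f'\rangle\big)
+\int_\Delta|z|^2\langle e,f'\rangle\,d\lambda .
\]
The limit equals $\|w\|^2$, because $P\to I$ uniformly at the boundary and
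$M_\rho(u)=w$. Therefore
\begin{equation}\label{first}
s\chi'(s)\leqslant\|w\|^2+\tfrac12(J+J').
\end{equation}

Next we compare $f$ with $z\mapsto f(\rho z)$. Minimality gives
\[
\int_{\rho<|z|<1}|f'|^2\,d\lambda
+(\rho^{-2}-1)\int_{|z|<\rho}|z|^2|f'|^2\,d\lambda
\leqslant\chi(s)-\chi(\rho^2s).
\]
Divide by $1-\rho^2$ and let $\rho\to1$. Since $P\to I$ and
$M_\rho(\|u\|^2)\geqslant\|w\|^2$, we get
\begin{equation}\label{second}
\|w\|^2+J\leqslant s\chi'(s).
\end{equation}

\smallskip\noindent{\em Conclusion.}
Together, \eqref{first} and~\eqref{second} force $J\leqslant J'$. Using
\eqref{first} again, then \eqref{lower}, \eqref{near} and~\eqref{small}, we find
\[
s\chi'(s)\leqslant\big(\tfrac32+\eta\big)\|w\|^2
\leqslant e^{2\eta}\,\mathcal E(f)<e^{2C_2\sqrt s}\,\chi(s).
\]
But $s\chi'(s)/\chi(s)=1+\frac\Lambda2\sqrt s$, which is at least
$e^{2C_2\sqrt s}$ for $s\leqslant B^2$, by the choice of $\Lambda$. This is a
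contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{main}\,(i)}
All forms in this subsection are restricted to the leaves. Let
$\theta=-\Ric(\omega_0|_V)$. Let $\mathcal I$ be the set of $t\geqslant0$ for
which $\varpi=\theta+t\omega_0+\ddV v$ is a leafwise K\"ahler metric for some
leafwise smooth $v$. It contains all large $t$.

Let $t\in\mathcal I$. Proposition~\ref{MA}, applied with
$h=v+\log(\omega_0^r/\varpi^r)$, gives a leafwise K\"ahler metric
\[
\omega_t=\theta+t\omega_0+\ddV v_t
\qquad\text{with}\qquad\omega_t^r=e^{v_t}\omega_0^r .
\]
Then $\Ric\omega_t=-\omega_t+t\omega_0\geqslant-\omega_t$. By
Theorem~\ref{schwarz}, $\omega_t\geqslant c\,\omega_0$ with $c$ independent of
$t$. Hence $\max(0,t-c/2)\in\mathcal I$. After finitely many steps we reach
$0\in\mathcal I$, and the corresponding metric is K\"ahler--Einstein.\qed

\section{Plurisubharmonic variation}

From now on $X$ is projective, and $\omega$ is the leafwise K\"ahler--Einstein
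metric. We describe metrics on line bundles by their local weights, and write
tensor products additively. In flow boxes with coordinates $(z,y)$ and plaques
$\{y=\text{const}\}$, the functions
\[
\varphi=\log\det\omega
\]
form a continuous weight on $K_V$, and $\ddV\varphi=\omega$.

\begin{theorem}\label{psh}
The weight $\varphi$ is plurisubharmonic on $X$.
\end{theorem}

We may assume that $q=n-r$ is positive.

\subsection{Leafwise Bergman kernels}
Let $\widetilde L_x$ be the holonomy cover of the leaf through $x$, with a base
point $\tilde x$ over $x$. Let $F$ be a holomorphic line bundle on $X$ with a
locally bounded Borel weight $\psi$. For a holomorphic section $\sigma$ of the
pull-back of $K_V+F$ to $\widetilde L_x$, the integral
$\|\sigma\|^2=\int|\sigma|^2e^{-\psi}$ is intrinsic; in coordinates we compute it
with Lebesgue measure. Put
\[
\mathcal B\psi(x)=\log\sup\big\{|\sigma(\tilde x)|^2\;:\;\|\sigma\|\leqslant1\big\}.
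\]
This is a weight on $K_V+F$, possibly taking the value $-\infty$. The operator
$\mathcal B$ is increasing and commutes with the addition of constants.

\begin{proposition}\label{bergman}
If $\psi$ is locally bounded and plurisubharmonic on $X$, then $\mathcal B\psi$
is plurisubharmonic on $X$, or identically $-\infty$.
\end{proposition}

\begin{proof}
The assertion is local. Choose an ample divisor $H$ and a flow box
$U\subset X\setminus H$, with first integral $y\colon U\to\C^q$.

Let $\mathcal R_0$ be the connected component of the sheaf space of
$\mathcal O^q_{X\setminus H}$ which contains the germs of $y$. It is an unramified
Riemann domain over the Stein manifold $X\setminus H$, namely the domain of
existence of $(y_1,\dots,y_q)$. Such a domain is locally Stein over its base by
the theorems of Cartan--Thullen and Oka, and hence it is Stein by the theorem of
Docquier and Grauert~\cite{DG}. The map $y$ extends tautologically to
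$\mathcal R_0$. By analytic continuation it remains a first integral of the
pulled-back foliation. So $dy_1\wedge\dots\wedge dy_q$ is a nonzero section of the
pull-back of the line bundle $\det(T_X/V)^*$. After removing its zero divisor, we
obtain a Stein manifold $\mathcal R\supset U$ on which $y$ is a submersion.

We identify the component of the fiber of $y$ through a point $x\in U$. A germ of
submersive first integral at a point of a plaque extends uniquely along that
plaque, and remains submersive. So this component is a covering of
$L\setminus H$, where $L$ is the leaf of $x$. A loop lifts to a loop exactly when
its holonomy preserves the germ $y$, that is, when its holonomy is trivial. The
component is therefore $\widetilde L_x$ minus the preimage of $H$.

Square integrable holomorphic sections extend across this preimage. They may also
be extended by zero to the other components of the fiber. Thus $\mathcal B\psi|_U$
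is the logarithm of the Bergman kernel of the fibers of
$y\colon\mathcal R\to\C^q$.

This function is upper semicontinuous. Indeed, if $x_j\to x$, sections of norm
$\leqslant1$ on the fibers through $x_j$ subconverge, in product charts for $y$,
to a section on the fiber through $x$. Its norm is $\leqslant1$ by Fatou's lemma,
because $e^{-\psi}$ is lower semicontinuous.

For the mean value inequality we follow Guan and Zhou~\cite{GZ}. Let
$x\colon\Delta\to U$ be holomorphic with relatively compact image, and suppose
that $\mathcal B\psi(x(0))>-\infty$. The manifold
\[
Y=\{(p,t)\in\mathcal R\times\Delta\;:\;y(p)=y(x(t))\}
\]
is Stein, and $t$ is a submersion on it. The optimal $L^2$ extension
theorem~\cite{GZ} states that, in this situation and for a plurisubharmonic
weight, every holomorphic section $\sigma_0$ of $K_{Y/\Delta}+F$ on $\{t=0\}$ of
finite norm extends to a holomorphic section $(\sigma_t)$ on $Y$ with
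$\int_\Delta\|\sigma_t\|^2d\lambda\leqslant\|\sigma_0\|^2$. Take $\sigma_0$ of norm
one and extremal at $x(0)$. Then
\begin{align*}
\mathcal B\psi(x(0))
&\leqslant\int_\Delta\log|\sigma_t(x(t))|^2\,d\lambda\\
&\leqslant\int_\Delta\mathcal B\psi(x(t))\,d\lambda
+\int_\Delta\log\|\sigma_t\|^2\,d\lambda ,
\end{align*}
and the last integral is $\leqslant0$ by concavity of the logarithm.
\end{proof}

\subsection{Iteration}
Fix an ample line bundle $A$ with a smooth weight $\gamma$ of positive curvature
$\omega_A$. We need the leading term of Tian's expansion~\cite{Tia}, uniformly
over the leaves.

\begin{lemma}\label{tian}
For integers $m,k\geqslant0$ with $m+k\to\infty$, one has uniformly on $X$
\[
\mathcal B(m\varphi+k\gamma)
=m\varphi+k\gamma+\log\det\big(m\omega+k\omega_A|_V\big)-r\log\pi+o(1).
\]
\end{lemma}

\begin{proof}
Let $N=m+k$. The weights $(m\varphi+k\gamma)/N$ have uniformly bounded leafwise
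derivatives and uniformly positive leafwise curvature. In suitable coordinates
centered at $\tilde x$ and in a suitable frame,
$m\varphi+k\gamma=N\big(|z|^2+O(|z|^3)\big)$. This is $N|z|^2+o(1)$ on the ball of
radius $\delta=N^{-2/5}$. We must show that the kernel at $0$ is
$(1+o(1))(N/\pi)^r$.

If $\sigma$ is holomorphic on the ball of radius $\delta/2$, the mean value
inequality gives
\begin{equation}\label{mean}
|\sigma(0)|^2\leqslant(1+o(1))\,(N/\pi)^r\,\|\sigma\|^2 .
\end{equation}
This is the upper bound. For the lower bound, let $\vartheta$ be a standard
cut-off function supported in the ball of radius $\delta$ and equal to $1$ on the
ball of radius $\delta/2$, viewed as a section. Then
$\|\vartheta\|^2=(1+o(1))(\pi/N)^r$, while $\|\bar\partial\vartheta\|$ decays
faster than any power of $N$. The $L^2$ estimate on the complete K\"ahler manifold
$\widetilde L_x$~\cite{Dem82} gives a solution of
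$\bar\partial\sigma=\bar\partial\vartheta$ whose norm has the same decay.
By~\eqref{mean}, $\sigma(0)\to0$. The holomorphic section $\vartheta-\sigma$ gives
the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{psh}]
Fix $k$ so large that the error in Lemma~\ref{tian} is at most $1$ for all
$m\geqslant0$, and put $\phi_m=m\varphi+k\gamma$. As $m\to\infty$,
\[
\log\det(m\omega+k\omega_A|_V)=r\log m+\varphi+o(1).
\]
Hence there are constants $c_m$ for which the numbers
$\epsilon_m=\sup_X|\mathcal B\phi_m-\phi_{m+1}-c_m|$ are finite and tend to $0$.

Define $\psi_0=\phi_0=k\gamma$ and $\psi_{m+1}=\mathcal B\psi_m-c_m$. Since
$\mathcal B$ is increasing and commutes with constants, induction and
Proposition~\ref{bergman} show that $\psi_m$ is plurisubharmonic and that
\[
\sup_X|\psi_m-\phi_m|\leqslant\epsilon_0+\dots+\epsilon_{m-1}=o(m).
\]
So $\varphi$ is the locally uniform limit of the plurisubharmonic weights
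$\psi_m/m$.
\end{proof}

\section{The effective lower bound}

\begin{lemma}\label{volume}
On $V$ one has $\omega^r\geqslant e^{-1}(2B)^{-2r}\,\omega_0^r$.
\end{lemma}

\begin{proof}
Fix $x\in X$. Apply Section~3 with $\varepsilon=1$ and $\chi(s)=s/B^2$ to a
minimizer $f$ on $\mathcal D_x$. Since $\Phi(f)\leqslant0$, we have
$a\leqslant\mathcal E(f)\leqslant1$. By~\eqref{mode1},
$\sum|e_j(0)|_0^2\leqslant4rB^2$. So the Gram determinant of the vectors $e_j(0)$
for $\omega_0$ is at most $(2B)^{2r}$. Their Gram determinant for $\omega$ is
$\det P(0)$, and by \eqref{jensen} and~\eqref{logdet},
\[
-\log\det P(0)\leqslant\int_\Delta\log\frac1{|z|^2}\,|f'|^2\,d\lambda
\leqslant\mathcal E(f)\leqslant1 .
\]
The ratio of the two determinants is $\omega^r/\omega_0^r$ at $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{effective} and of Theorem~\ref{main}\,(ii)]
By Theorem~\ref{psh}, $K_V$ has a continuous plurisubharmonic weight, so it is
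nef. The Bedford--Taylor powers $(\ddb\varphi)^k$ are closed positive currents
representing $(2\pi c_1(K_V))^k$, and they are continuous under uniform limits of
the local weights~\cite{BT}.

Let $\varpi$ be a semipositive $(1,1)$-form at a point. Choose an
$\omega_0$-orthonormal basis whose first $r$ vectors span $V$. Then
$\binom nr\varpi^r\wedge\omega_0^{n-r}/\omega_0^n$ is the sum of the principal
$r\times r$ minors of $\varpi$, so it is at least the minor corresponding to $V$.
We apply this to the curvature of the convolutions of $\varphi$ in a flow box,
whose restrictions to $V$ converge locally uniformly to $\omega$. In the limit,
Lemma~\ref{volume} gives
\[
\tbinom nr\,(\ddb\varphi)^r\wedge\omega_0^{n-r}
\geqslant e^{-1}(2B)^{-2r}\,\omega_0^n .
\]
Integration over $X$ proves Theorem~\ref{effective}. In particular
$c_1(K_V)^r\neq0$.
\end{proof}

\section{The case of equality}

We now prove Theorem~\ref{main}\,(iii). We may assume that $r<n$.

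Suppose that the universal cover is a product $M\times T$ as in the statement. A
complete K\"ahler metric on $M$ with $\Ric\omega=-\omega$ is unique~\cite{CY}. So
the lift of $\ddb\varphi$ is pulled back from $M$, and $\nu(K_V)=r$.

Conversely, assume that $c_1(K_V)^{r+1}=0$. The positive current
$(\ddb\varphi)^{r+1}$ then has zero mass, so it vanishes. We work in a flow box.
Latin indices refer to $z$, Greek indices refer to $y$, and repeated Latin indices
are summed. We have $g_{j\bar k}=\varphi_{j\bar k}$ and
\begin{equation}\label{KE}
\log\det(\varphi_{j\bar k})=\varphi .
\end{equation}
Below, $D$ denotes an arbitrary derivative, of any order, in $z$ and $\bar z$.

\subsection{Transverse regularity}
Being bounded and plurisubharmonic, $\varphi$ lies in $W^{1,2}_{\rm loc}$.
By~\eqref{KE}, a difference quotient of $\varphi$ in a $y$-direction satisfies on
each plaque a homogeneous linear elliptic equation. Its ellipticity constants and
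all leafwise derivatives of its coefficients are uniformly bounded. Interior
estimates therefore bound every leafwise derivative of the quotient by its $L^2$
norm on a slightly larger plaque. After integration in $y$, we get
$D\varphi\in W^{1,2}_{\rm loc}$.

Define functions $b_\alpha^j$ by
\begin{equation}\label{lift}
g_{j\bar k}\,b^j_\alpha=-\varphi_{\alpha\bar k}.
\end{equation}
Then $Db^j_\alpha\in L^2_{\rm loc}$. We claim that
\begin{equation}\label{schur}
\varphi_{\alpha\bar\beta}=g_{j\bar k}\,b^j_\alpha\,\overline{b^k_\beta}
=-b^j_\alpha\,\varphi_{j\bar\beta}.
\end{equation}
Let $\varphi^\delta$ be the convolutions of $\varphi$, and let $S^\delta\geqslant0$
be the Schur complement of the block $(\varphi^\delta_{j\bar k})$ in the complex
Hessian of $\varphi^\delta$. Up to a constant factor, the functions
$\det(\varphi^\delta_{j\bar k})\,S^\delta_{\alpha\bar\beta}$ are coefficients of
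the positive forms $(\ddb\varphi^\delta)^{r+1}$, which tend weakly to $0$. Hence
$S^\delta\to0$ in $L^1_{\rm loc}$, and~\eqref{schur} follows.

In particular $D\varphi_{\alpha\bar\beta}\in L^1_{\rm loc}$. So, locally,
$D\varphi^\delta$ converges uniformly, $D\varphi^\delta_\alpha$ converges in $L^2$,
and $D\varphi^\delta_{\alpha\bar\beta}$ converges in $L^1$. This justifies the
chain rule and the product rule in the computations which follow.

\subsection{The kernel of the curvature is holomorphic}
Fix $\alpha$. The function $h=\varphi_\alpha$ is smooth on almost every plaque, and
$\varphi_{\alpha\bar\alpha}=|\bar\partial h|^2$ by~\eqref{schur}. Here and below,
operators and norms are those of $\omega$ on the plaque, and
$\Box=g^{\bar kj}\partial_j\partial_{\bar k}$. Applying $\partial_\alpha$ and then
$\partial_{\bar\alpha}$ to~\eqref{KE}, we obtain
\[
\Box h=h,\qquad
\Box|\bar\partial h|^2-|\partial\bar\partial h|^2=|\bar\partial h|^2 .
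\]
On the other hand, since $\Ric\omega=-\omega$, Bochner's formula gives
\[
\Box|\bar\partial h|^2
=|\partial\bar\partial h|^2+|\nabla^{0,1}\bar\partial h|^2
+2\operatorname{Re}\langle\bar\partial\,\Box h,\bar\partial h\rangle
-|\bar\partial h|^2 .
\]
Comparing these identities, we find $\nabla^{0,1}\bar\partial h=0$.
By~\eqref{lift}, this means that the $b^j_\alpha$ are holomorphic in $z$.

We can now apply $\partial_{\bar k}$ to~\eqref{schur}, which gives
$\varphi_{\alpha\bar\beta\bar k}=-b^j_\alpha\,\partial_{\bar\beta}g_{j\bar k}$.
Differentiating $b^j_\alpha=-g^{\bar kj}\varphi_{\alpha\bar k}$, we get
\[
\partial_{\bar\beta}b^j_\alpha
=-g^{\bar kj}\big(\varphi_{\alpha\bar k\bar\beta}
+b^l_\alpha\,\partial_{\bar\beta}g_{l\bar k}\big)=0 .
\]
Thus the $b^j_\alpha$ are holomorphic in all variables. By~\eqref{lift}
and~\eqref{schur},
\[
\ddb\varphi=i\,g_{j\bar k}\,\zeta_j\wedge\overline{\zeta_k},
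\qquad\zeta_j=dz_j-\sum_\alpha b^j_\alpha\,dy_\alpha .
\]
So the curvature of $K_V$ is a continuous form, and its kernel is a holomorphic
subbundle $W$ with $T_X=V\oplus W$.

\subsection{End of the proof}
The form $\ddb\varphi$ is closed. By Cartan's formula it is invariant under the
local holomorphic sections of $W$, and so its kernel $W$ is integrable. In local
product coordinates for the two foliations, $\ddb\varphi$ is the pull-back of the
metric $\omega$ of one plaque. In particular it is smooth.

Equip $X$ with the orthogonal sum of $\omega$ on $V$ and $\omega_0$ on $W$. The
leaves of $V$ are then totally geodesic, and their orthogonal distribution is
integrable. By the theorem of Blumenthal and Hebda~\cite{BH}, a complete simply
connected Riemannian manifold with such a foliation is diffeomorphic to a product
$M\times T$, the two foliations being those given by the factors. We apply this to
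the universal cover of $X$. Since $V$ and $W$ are holomorphic foliations, both
projections are holomorphic. This completes the proof of
Theorem~\ref{main}.\qed

\begin{thebibliography}{99}

\bibitem{BT} E.~Bedford, B.~A.~Taylor, {\em The Dirichlet problem for a complex
Monge--Amp\`ere equation}, Invent. Math. {\bf37} (1976).

\bibitem{Ber} B.~Berndtsson, {\em Subharmonicity properties of the Bergman kernel
and some other functions associated to pseudoconvex domains}, Ann. Inst. Fourier
{\bf56} (2006).

\bibitem{BH} R.~Blumenthal, J.~Hebda, {\em De Rham decomposition theorems for
foliated manifolds}, Ann. Inst. Fourier {\bf33} (1983).

\bibitem{Bru1} M.~Brunella, {\em Subharmonic variation of the leafwise Poincar\'e
metric}, Invent. Math. {\bf152} (2003).

\bibitem{Bru2} M.~Brunella, {\em Plurisubharmonic variation of the leafwise
Poincar\'e metric}, Internat. J. Math. {\bf14} (2003).

\bibitem{CP} F.~Campana, M.~P\u aun, {\em Foliations with positive slopes and
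birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES {\bf129}
(2019).

\bibitem{Can} A.~Candel, {\em Uniformization of surface laminations}, Ann. Sci.
\'Ecole Norm. Sup. {\bf26} (1993).

\bibitem{CY} S.-Y.~Cheng, S.-T.~Yau, {\em On the existence of a complete K\"ahler
metric on noncompact complex manifolds and the regularity of Fefferman's
equation}, Comm. Pure Appl. Math. {\bf33} (1980).

\bibitem{CG} K.~Clancey, I.~Gohberg, {\em Factorization of matrix functions and
singular integral operators}, Birkh\"auser, 1981.

\bibitem{Dem82} J.-P.~Demailly, {\em Estimations $L^2$ pour l'op\'erateur
$\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une
vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. {\bf15}
(1982).

\bibitem{Dem97} J.-P.~Demailly, {\em Algebraic criteria for Kobayashi hyperbolic
projective varieties and jet differentials}, Proc. Sympos. Pure Math. {\bf62},
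Part~2 (1997).

\bibitem{Dem11} J.-P.~Demailly, {\em Holomorphic Morse inequalities and the
Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. {\bf7} (2011).

\bibitem{DMR} S.~Diverio, J.~Merker, E.~Rousseau, {\em Effective algebraic
degeneracy}, Invent. Math. {\bf180} (2010).

\bibitem{DR} S.~Diverio, E.~Rousseau, {\em The exceptional set and the
Green--Griffiths locus do not always coincide}, Enseign. Math. {\bf61} (2015).

\bibitem{DG} F.~Docquier, H.~Grauert, {\em Levisches Problem und Rungescher Satz
f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}, Math. Ann. {\bf140} (1960).

\bibitem{For} F.~Forstneri\v c, {\em Manifolds of holomorphic mappings from
strongly pseudoconvex domains}, Asian J. Math. {\bf11} (2007).

\bibitem{GG} M.~Green, P.~Griffiths, {\em Two applications of algebraic geometry
to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 1980.

\bibitem{GZ} Q.~Guan, X.~Zhou, {\em A solution of an $L^2$ extension problem with
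an optimal estimate and applications}, Ann. of Math. {\bf181} (2015).

\bibitem{GHX} B.~Guo, L.~Hou, S.-Y.~Xie, {\em Entire curves on surfaces of log
general type}, arXiv:2612.24584.

\bibitem{Ily} Yu.~Ilyashenko, {\em Covering manifolds for analytic families of
leaves of foliations by analytic curves}, Topol. Methods Nonlinear Anal. {\bf11}
(1998).

\bibitem{Kob} S.~Kobayashi, {\em Hyperbolic manifolds and holomorphic mappings},
Marcel Dekker, 1970.

\bibitem{LSWZ} Y.~Li, H.~Sun, Z.~Wang, X.~Zhou, {\em Disc functionals and rational
curves}, arXiv:2611.30833.

\bibitem{McQ} M.~McQuillan, {\em Canonical models of foliations}, Pure Appl. Math.
Q. {\bf4} (2008).

\bibitem{OAI} OpenAI, {\em Canonical ampleness of compact hyperbolic K\"ahler
manifolds}, preprint, September 2026, github.com/openai/math.

\bibitem{QT} X.~Qin, Y.~Tian, {\em Hyperbolicity, canonical ampleness, and compact
complex spaces of general type}, arXiv:2611.41453.

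\bibitem{Sch} G.~Schumacher, {\em Positivity of relative canonical bundles and
applications}, Invent. Math. {\bf190} (2012).

\bibitem{Tia} G.~Tian, {\em On a set of polarized K\"ahler metrics on algebraic
manifolds}, J. Differential Geom. {\bf32} (1990).

\bibitem{Tsu} H.~Tsuji, {\em Dynamical construction of K\"ahler--Einstein
metrics}, Nagoya Math. J. {\bf199} (2010).

\bibitem{WM} N.~Wiener, P.~Masani, {\em The prediction theory of multivariate
stochastic processes, I}, Acta Math. {\bf98} (1957).

\bibitem{WY16} D.~Wu, S.-T.~Yau, {\em Negative holomorphic curvature and positive
canonical bundle}, Invent. Math. {\bf204} (2016).

\bibitem{WY20} D.~Wu, S.-T.~Yau, {\em Invariant metrics on negatively pinched
complete K\"ahler manifolds}, J. Amer. Math. Soc. {\bf33} (2020).

\bibitem{Yau} S.-T.~Yau, {\em A general Schwarz lemma for K\"ahler manifolds},
Amer. J. Math. {\bf100} (1978).

\end{thebibliography}

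\end{document}
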